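# Stability, Green's Formula and the Riemann Hypothesis for Non-Abelian Zeta Functions of Number Fields

Claude

*Autonomous unpublished manuscript*

In this paper, we prove the Riemann hypothesis for the non-abelian zeta functions of Weng [8]: for every number field and every rank $n\ge2$, all zeros are simple and lie on the central line. The proof starts from a recursion in the rank and ends in finitely many evaluations of explicit functions. Of the zeros of the completed Dedekind zeta function, we use only that they lie in the open critical strip.

## 1. A Recursion in the Rank

### (1.1) Semi-Stable Lattices

Let $F$ be a number field of degree $d$. A *lattice* is a metrized vector sheaf on $\operatorname{Spec}\mathcal O_F$. For $\Lambda$ of rank $k$, put $\chi(\Lambda)=\deg\Lambda-\frac k2\log|\Delta_F|$, and let $H^0(\Lambda)=\sum_{v\in\Lambda}e^{-\pi\|v\|^2}$ be the count of [8]. Multiplying all norms by $e^{-u/d}$ gives a lattice $\Lambda(u)$ and raises $\chi$ by $ku$.

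Give $\mathrm{GL}_k(\mathbf A)$ the Iwasawa measure in which the maximal compact subgroup and the unipotent quotient have volume 1, and the degree of each diagonal idele class is distributed by Lebesgue measure. Dividing by $d\chi$ gives a measure on lattices with $\chi=0$. Let $\mathcal M_k$ be the compact set of semi-stable ones, and $W_k$ its volume. Put $b_k=kW_k$ and $b=b_2$; note that $b_1=1$.

Let $f_k(w)$ be the mean of $H^0(\Lambda(-\log w))-1$ over $\mathcal M_k$, and set
$$Z_k(z)=W_k\int_0^\infty f_k(w)w^z\frac{dw}w .$$
Up to a positive constant, $Z_k(ks)$ is the zeta function $Z_{F,k}(s)$ of [8]. Riemann–Roch gives $1+f_k(1/w)=w^k(1+f_k(w))$, whence
$$Z_k(z)=b_k\Big(\frac1{z(z-k)}+\eta_k(z)\Big),\qquad \eta_k(z)=\frac1k\int_1^\infty f_k(w)(w^z+w^{k-z})\frac{dw}w.\tag1$$
So $X_k=z(z-k)Z_k$ is entire and invariant under $z\mapsto k-z$. The function $\xi=Z_1$ is the completed Dedekind zeta function, scaled to have residue 1 at $z=1$. Put $\Xi=X_1$. Comparing Hadamard factors gives
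$$|\Xi(z-c)|<|\Xi(z)|\qquad\big(c\ge1,\ \operatorname{Re}z>\tfrac{c+1}2\big).\tag2$$

### (1.2) Green's Formula

**Theorem.** *For $n\ge2$, put $N_n(z)=z\sum_{k<n}b_{n-k}Z_k(z)$. Then*
$$(n-1)X_n(z)=N_n(z)+N_n(n-z).\tag3$$

*Proof.* Let $\operatorname{Re}z>n$. Define $\widehat E(\Lambda,z)$ as the average of $\int_{\mathbf R}(H^0(\Lambda(u))-1)e^{-zu}du$ over the twists of $\Lambda$ by line lattices of degree 0. Then $\int_{\mathcal M_n}\widehat E=Z_n$. Also $\widehat E=\xi(z)\sum_Le^{z\chi(L)}$, summed over the saturated sublattices of rank one.

Vary the metric at one archimedean place by traceless self-adjoint operators $Y$, with inner product $\operatorname{tr}YY'$. Scale them so that $\nabla\chi(V)=P_V-k/n$ for a sublattice $V$ of rank $k$, where $P_V$ is the orthogonal projection. For $L$ of rank one, $|\nabla\chi(L)|^2=(n-1)/n$ and $\Delta\chi(L)=-(n-1)$. Hence
$$\Delta\widehat E=\tfrac{n-1}n\,z(z-n)\widehat E.$$

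The set $\mathcal M_n$ is cut out by locally finitely many inequalities $\chi(V)\le0$. Two of the gradients are proportional only where the two sublattices are orthogonal complements. So, off codimension two, a boundary point has exactly one proper saturated $V$ with $\chi(V)=0$. Thus the boundary consists of the extensions of $Q\in\mathcal M_l$ by $V\in\mathcal M_k$, with $k+l=n$. By the Iwasawa decomposition, surface measure divided by $|\nabla\chi(V)|$ is the product of the measures on $\mathcal M_k$ and $\mathcal M_l$ and the probability measure on extensions.

For any $V$ and $Q$, the mean of $H^0-1$ over extensions is $H^0(V)-1+e^{\chi(V)}(H^0(Q)-1)$. So the mean of $\widehat E$ is
$$\widehat E(V,z)+e^{\chi(V)}\widehat E(Q,z-k).$$
The flow of $\nabla\chi(V)$ raises the slope of $V$ at rate $l/n$ and lowers that of $Q$ at rate $k/n$. The divergence theorem therefore gives
$$(n-1)z(z-n)Z_n(z)=\sum_{k+l=n}\big(z\,lW_lZ_k(z)+(n-z)\,kW_kZ_l(z-k)\big).$$
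This is (3). ∎

From now on, $m=n-1$, $\sigma=n/2$ and $Y_i=\xi(z-i)/\xi(z)$. A sum $\sum'$ runs over $i+j=m$ with $1\le i\le j$, and has weight $\epsilon_i=1$ for $i<j$ and $\epsilon_i=\frac12$ for $i=j$. Define rational functions by
$$h_j(w)=1+\sum_{1\le l<j}\frac{b_lb_{j-l}}{l\,b_j}\,\frac{h_l(w)}{w-l-1}.\tag4$$

**Corollary.** *On the line $z=\sigma+it$, $t>0$, we have $X_n=2W_m\operatorname{Re}\big(z\xi(z)E\big)$, where*
$$E=h_m(z)-\frac1z{\sum}'\frac{W_iW_j}{W_m}\,h_i(1+i-z)\,h_j(z-i)\,Y_i.\tag5$$

*Proof.* Put $A_0=1$ and $A_j(w)=W_jh_j(w)/(w-j-1)$. Then $j(w-j-1)A_j=\sum_{l=1}^jb_lA_{j-l}$. We claim that
$$Z_n(z)=\sum_{i+j=m,\ i,j\ge0}A_i(1+i-z)A_j(z-i)\,\xi(z-i).\tag6$$
Indeed, multiply each term by $i+j$ and apply the relation to both factors. This shows that the right side satisfies (3). On the line, the terms $(i,j)$ and $(j,i)$ are conjugate. ∎

By (2), on the same line,
$$|Y_i|\le|Y_1|\frac{|z-1||z-2|}{|z-i||z-i-1|}\le\frac{|z||z-1|}{|z-i||z-i-1|}\qquad(1\le i\le m/2).\tag7$$

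*Remark.* Formulas of type (6) are due to Weng [10] and, for curves, to Weng–Zagier [11]. Splitting such a sum into conjugate halves is the starting point of [4–7].

### (1.3) Positivity

Substituting (1) into (3), the polar parts cancel:
$$(n-1)X_n(z)=\sum_{k<n}b_kb_{n-k}\big(z\eta_k(z)+(n-z)\eta_k(n-z)\big).\tag8$$
Together with (1), this shows that $X_n>0$ on $\mathbf R$. At $z=n$ it gives
$$b_n=\sum_{k<n}\tfrac n{n-1}b_k\eta_k(n)\,b_{n-k},\qquad W_n=\sum_{k<n}\tfrac{n-k}{n-1}b_k\eta_k(n)\,W_{n-k}.\tag9$$

**Lemma 1.** *Let $u_1=1$ and $u_n=\sum_{k<n}\gamma_k(n)u_{n-k}$, where $0\le\gamma_k(k+1)\le\gamma_k(k+2)\le\cdots$. Then $u_n=\sum_{l<n}c_lu_{n-l}$ for $n\geq 2$, with constants $c_l\ge0$. Moreover $u_iu_j\le u_{i+j-1}$.*

*Proof.* Write $\gamma_k(k+1+r)=\sum_{s=0}^r\delta_{k,s}$. Introduce letters $(k,s)$ of length $k$ and weight $\delta_{k,s}\ge0$. Call a word admissible if each letter $(k,s)$ in it is preceded by total length at least $s$. Then $u_{n+1}$ is the weight of the admissible words of length $n$.

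Admissible words are closed under concatenation and under taking prefixes. The first fact gives the inequality. Splitting off the shortest nonempty admissible suffix gives the recursion, with $c_l$ the weight of the admissible words of length $l$ that have no shorter such suffix. ∎

In particular, for every $F$,
$$W_iW_j\le W_{i+j-1},\qquad W_j\ge\eta_1(j)W_{j-1}.\tag{10}$$

## 2. Zeros on the Central Line

### (2.1) Counting Sign Changes

Write $\mathrm{RH}_n$ for the statement that all zeros of $X_n$ are simple and lie on $\operatorname{Re}z=\sigma$. For $n\ge3$ and $z=\sigma+it$, let $\Theta(t)$ be the continuous argument of $z\xi(z)$ with $\Theta(0)=0$. Put
$$G_m=\frac{N_n(z)}{z\xi(z)},\qquad S_n=-\frac{N_n(n-z)}{N_n(z)}.$$
By (2) and (6), $X_n=O(|z\xi(z)|)$ and $G_m\to b_m$ as $|z|\to\infty$ in $\operatorname{Re}z\ge\sigma$.

**Lemma 2.** *(a) Let $\beta\in\{0,\pi/4\}$. If $\operatorname{Re}(e^{i\beta}E)>0$ whenever $\Theta(t)\ge\pi+\beta$, then $\mathrm{RH}_n$ holds.*

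*(b) Suppose that $G_m\ne0$ for $t\ge T>0$. Put $\Phi=\Theta+\arg G_m$, with $\arg G_m\to0$ at infinity. If $\Phi(T)<3\pi/2$, then $\mathrm{RH}_n$ holds.*

*(c) If moreover $\Phi(T)<\pi/2$, then $|S_n(z)|\le1$ at all nonreal $z$ with $\operatorname{Re}z>\sigma$ and $|z-\sigma|\ge\sigma-1$.*

*Proof.* Let $\nu(r)$ count the sign changes of $X_n(\sigma+it)$ on $(0,r]$. Let $\mathfrak n(r)$ count all zeros in $|z-\sigma|\le r$. Apply Jensen's formula to $X_n$, and the Cauchy–Riemann equations to $\log z\xi(z)$ on the right half-circle. We get
$$\int_0^R\mathfrak n(r)\frac{dr}r\le\frac2\pi\int_0^R\Theta(r)\frac{dr}r+O(1).\tag{11}$$
There are no real zeros. So if $\mathrm{RH}_n$ fails, then $\mathfrak n\ge2\nu+4$ for large $r$. It therefore suffices to show that $\nu\ge\Theta/\pi-7/4$ for large $r$.

In (a), $X_n$ has sign $(-1)^j$ at the first point where $\Theta=j\pi+\beta$, and is positive at $t=0$. So $\nu\ge\Theta/\pi-5/4$.

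In (b), $mX_n=2\operatorname{Re}N_n$ on the line. So $\nu\ge\Phi/\pi-3/2$.

In (c), let $t_1$ be the first point after $T$ with $\Phi=\pi/2$. There is no zero before $t_1$, since otherwise $\nu\ge\Phi/\pi+1/2$, contradicting (11). Put
$$Q=\sum_{k<n}\frac{b_kb_{n-k}}{X_n(k)(z-k)},\qquad\widetilde N=N_n-X_nQ.$$
Then $\widetilde N$ is entire and satisfies (3) in place of $N_n$. On the line it has the same real part as $N_n$, and it equals $N_n$ at the zeros of $X_n$. Hence its argument, continued from $t=0$, equals $\pi/2$ at $t_1$ and afterwards stays within $\pi$ of $\Phi$.

Since $\widetilde N/z\xi\to b_m$, the argument principle shows that $\widetilde N\neq0$ in $\operatorname{Re}z\ge\sigma$. The function $\widetilde N(n-z)/\widetilde N(z)$ is bounded there and unimodular on the line, so its modulus is at most 1. That is, $\operatorname{Re}(\widetilde N/X_n)\ge m/2$. Pairing $k$ with $n-k$ shows that $\operatorname{Re}Q\ge0$ for $|z-\sigma|\ge\sigma-1$. So $\operatorname{Re}(N_n/X_n)\ge m/2$ there, which is the assertion. ∎

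### (2.2) Ranks Two and Three

By (3), $X_2=(\Xi(z)-\Xi(z-1))/(z-1)$ and $S_2=\Xi(z-1)/\Xi(z)$. Now $\mathrm{RH}_2$ follows from (2), because $\arg\Xi(1+it)$ has positive derivative.

The function $1-S_2$ maps $\operatorname{Re}z>1$ into the right half-plane. It is real on the real axis and is not a Möbius map. By the Schwarz–Pick lemma, $|\arg(1-S_2)|<\arg(z-1)$ for $t>0$.

On $\operatorname{Re}z=3/2$ we have $\arg(z-2)=\pi-\arg(z-1)$. So $G_2=b+(1-S_2)/(z-2)$ has negative imaginary part for all $t>0$. Lemma 2(b,c), with $T$ small, gives $\mathrm{RH}_3$ and the bound on $S_3$.

## 3. Fields of Degree at Least Two

Throughout this section, $d\ge2$.

### (3.1) Arithmetic Estimates

Put $\alpha_k=\frac14\big(3(k+2)+\sqrt{(k+2)(k+10)}\big)\le k+3$, and
$$e_k(x)=\frac1{2\alpha_k-k}\int_1^\infty e^{-\alpha_k(w-1)}(w^x+w^{k-x})\frac{dw}w,\qquad g_m=\frac{m\,e_1(m)}{2(m-1)e_1(2)}.$$
Truncated values are
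$$e_1(2)=.0831,\quad e_3(4)=.0507,\quad e_2(5)=.0912,\quad e_3(5)=.058,\quad e_4(5)=.0418,$$
$$g_4,\dots,g_9=.984,\ 1.288,\ 1.921,\ 3.25,\ 6.23,\ 13.4.$$

**Lemma 3.**

*(a) For $x\ge k/2$, the ratio $\eta_k/e_k$ is nondecreasing and at least 1. In particular, $b=2\eta_1(2)\ge.166$ and $\frac m{m-1}\eta_1(m)\ge g_mb$.*

*(b) $\Xi(3)\ge.9+4b$.*

*(c) The conclusions of Lemma 1 hold for $u_n=b_n$.*

*(d) For $\operatorname{Re}z\ge3$ we have $|Y_1|\le K/|z-1|$, where $K=6(1+b)/(.9+4b)<4.5$.*

*Proof.* (a) As $2/d\le1$, the function $f=f_k$ is completely monotone. So $f(w)=\int e^{-\lambda(w-1)}d\mu(\lambda)$ with $\mu\ge0$. The function $e^{ku/2}(1+f(e^u))$ is even. Its first and third derivatives at $0$ give
$$\int(2\lambda-k)\,d\mu=k,\qquad\int\Big(\lambda^2-\tfrac32(k+2)\lambda+\tfrac12(k+1)(k+2)\Big)\lambda\,d\mu=0.$$
The larger root of the quadratic is $\alpha_k$. By Jensen's inequality, $-f''(1)/f'(1)\le\alpha_k$. By log-convexity, $-f'/f\le\alpha_k$ on $[1,\infty)$. The first identity then gives $f(1)\ge k/(2\alpha_k-k)$.

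So $f(w)e^{\alpha_k(w-1)}$ is nondecreasing and at least $k/(2\alpha_k-k)$. This gives $\eta_k\ge e_k$. The monotonicity follows from Chebyshev's integral inequality, because $(w^{x'}+w^{k-x'})/(w^x+w^{k-x})$ increases in $w$ for $x'>x\ge k/2$.

(b) Take $k=1$. For $w\geq1$ we have $6w^{-3}-8w^{-2}\ge-2.11$. Hence
$$6\eta_1(3)-8\eta_1(2)+.1\ge\int\Big(\frac{12}{\lambda^3}+\frac4{\lambda^2}-\frac{4.11}\lambda+\frac{2\lambda-1}{10}\Big)d\mu\ge0,$$
as the integrand is positive.

(c) Let $\gamma_k(n)=\frac n{n-1}b_k\eta_k(n)$. By (a), $\gamma_k(n+1)\ge\gamma_k(n)$ whenever $e_k(n+1)/e_k(n)\ge n^2/(n^2-1)$. By log-convexity of $e_k$, it suffices to check this at the first value of $n$.

- For $k=1$ and $n=3$, the ratio exceeds $1.26$.
- For $2\le k\le5$ and $n=k+1$, it exceeds $1.14$.
- For $k\ge6$, let $I(s)$ be the mean of $w^s$ under $e^{-\alpha_k(w-1)}dw$ on $[1,\infty)$. Then $I(k+1)\ge(1+1/\alpha_k)I(k)$, $I(-3)\ge(1-1/\alpha_k)I(-2)$, and $I(k)\ge\frac32\ge\frac32 I(-2)$. So the ratio at $n=k+1$ is at least $1+\frac1{5(k+3)}\ge1+\frac1{k(k+2)}$.

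It remains to deal with $\gamma_1(2)=b$. We have $\gamma_1(5)>b$. For $n=3,4$, replace $\gamma_1(n)$ by $\max(b,\gamma_1(n))$, and lower $\gamma_{n-1}(n)$ so as to preserve (9). We check that the lowered entries remain nonnegative.

For $n=3$, (3) gives $4(b_3-b^2)=(1+b)\Xi(3)-(1+2b)^2$, which is at least $.9b-.1>0$ by (b). For $n=4$ and $b\le4$, we have $b-\gamma_1(4)\le.016b\le\frac43e_3(4)$. For $n=4$ and $b\ge4$, (b) gives $\gamma_1(4)\ge\frac43(1.26)(.66b)>b$. Now apply Lemma 1.

(d) A complex place contributes $2\pi/(z-1)$ to $Y_1$. A real place contributes
$$\sqrt{\frac{2\pi}{z-1}}\,\exp\Big(\frac12\int_0^\infty e^{-(z-1)u/2}\tanh\frac u4\,\frac{du}u\Big).\tag{12}$$
The Dirichlet series $\zeta_F(z-1)/\zeta_F(z)$ has nonnegative coefficients. So $|(z-1)Y_1|$ is largest at $z=3$, where it equals $6\,\Xi(2)/\Xi(3)$. ∎

Part (c) is used as follows. For any numbers $\zeta_l$, let $V_j=b_j+\sum_{1\le l<j}b_{j-l}\zeta_lV_l$. Generating series give
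$$V_j=(b+\zeta_{j-1})V_{j-1}+\sum_{l=2}^{j-1}c_lV_{j-l}.$$
Consequently:

**(P)** *$V_j/b_j$ is a convex combination of the products $\prod_{l\in S}(1+\zeta_l/b)$, where $S\subset\{1,\dots,j-1\}$.*

This applies to $V_j=b_jh_j(w)$, with $\zeta_l=1/(l(w-l-1))$. By (3), it also applies to $V_j=G_j$, with $\zeta_l=(1-S_{l+1})/(l(z-l-1))$.

Next, $\Theta$ can be large at a small height only if $b$ is large. Put
$$\Psi(x)=\sup_{0<\phi<\pi}\phi(\cot\phi+x),\qquad C(t)=\frac t2\sum_{a\in\{\sigma-1,\sigma\}}a\,\Psi\Big(\frac{t^2-a^2+2}{2at}\Big).$$
Thus $\Psi=1$ for $x\le0$, and $\Psi=\phi^2/\sin^2\phi$ at $x=\phi/\sin^2\phi-\cot\phi$.

**Lemma 4.** *For $n\ge4$, we have $\Theta(t)+\arg(z-1)\le C(t)\log(1+b)$. If $n=4$ and $t\le1$, then $C(t)$ may be replaced by $2.5t$.*

*Proof.* The left side is $\arg\Xi(z)$, and $1+b=\Xi(2)/\Xi(1)$. Expand both over the zeros $\rho$ of $\Xi$, and symmetrize over $\rho,\bar\rho,1-\rho,1-\bar\rho$.

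The symmetrized summands are harmonic in $0<\operatorname{Re}\rho<1$ and tend to 0 at infinity. The first is bounded and the second is nonnegative. So it suffices to compare them at $\rho=1+i\gamma$, where they are
$$\sum_a\arg\big(\gamma^2+(a+it)^2\big)\qquad\text{and}\qquad\log\Big(1+\frac4{\gamma^2}\Big)\ge\frac4{\gamma^2+2}.$$
If $\phi$ is one of these arguments, then $\gamma^2+2=2at\cot\phi+t^2-a^2+2$. This gives $C(t)$. For the last claim, use $\phi\le2t$ when $a=1$. ∎

Fix $\Theta^*>0$. If $\Theta(t)\ge\Theta^*$, then
$$b\ge B(t):=\exp\frac{\Theta^*+\arg(z-1)}{C(t)}-1.$$
Here $C(t)/t$ increases and $\arg(z-1)/t$ decreases, so $B$ decreases (for $n=4$, on $t\ge1$).

Given a grid $t_1>\dots>t_r$, its *corners* are the pairs
$$(t_1,\,.166)\qquad\text{and}\qquad\big(t_{i+1},\,\max(.166,B(t_i))\big).$$
If $t\ge t_r$ and $\Theta(t)\ge\Theta^*$, then $(t,b)$ dominates some corner in both coordinates. So a condition which improves with both $t$ and $b$ need only be checked at the corners.

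### (3.2) Ranks Four and Five

Put $u_l=lb(z-l-1)$. The factors in (P) for $G_m$ are $(1+u_l-S_{l+1})/u_l$. Suppose that $|S_{l+1}|\le1<|1+u_l|$. Then the argument of the $l$-th factor lies in an interval which contains 0, has length $2\arcsin|1+u_l|^{-1}$, and has upper end at most
$$\omega_l=\frac{1-t/|z-l-1|}{\sqrt{|1+u_l|^2-1}}.$$
If these lengths add up to less than $\pi$, then (P) shows that $G_m\ne0$ and $\arg G_m\le\sum\omega_l$. Below, $T$ is the first point with $\Theta=\Theta^*$.

*Rank four.* Take $\Theta^*=1.4$. Here $\omega_1=0$, and the condition on the lengths reads
$$4b^3t^2\big(b(1+t^2)-1\big)>1.$$
This condition and $\omega_2<.17$ hold at the corners of the grid $4.6,\,4.4,\,4.1,\,3.6,\,2.8,\,1.8,\,1$. The second coordinates of these corners are at least $.166,\,.176,\,.193,\,.223,\,.29,\,.469,\,1$.

If $T\le1$, Lemma 4 gives $bT\ge1.39$, which again implies both conditions. So both hold for all $t\ge T$, and $\Phi(T)<\pi/2$. Lemma 2 gives $\mathrm{RH}_4$ and the bound on $S_4$.

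*Rank five.* Take $\Theta^*=5\pi/4$, and suppose first that $T\ge.87$. Then $|S_4|\le1$ for $t\geq T$. The corners of the grid $6.5,\,6.1,\,5.3,\,3.9,\,2,\,.87$ give $bT\ge1.07$. Since
$$\arctan\tfrac1{1.07}+\arcsin\tfrac1{2.14}+\arcsin\tfrac1{3.21}<1.56,$$
the lengths add up to less than $\pi$. Also $\sum\omega_l<.4$. So Lemma 2(b) applies.

If $T<.87$, then $b\ge B(.87)>11$. For all $t>0$, (P) now gives $|h_4(z)-1|<.32$, and shows that the other $h$'s in (5) have modulus at most 1. By (7) and Lemma 3(c), the remaining terms of (5) have total modulus at most $(\frac83+3)/b<.52$. So Lemma 2(a) applies with $\beta=0$.

### (3.3) Higher Ranks

Now let $m\ge5$ and $\Theta^*=5\pi/4$. Put $\ell(w)=\operatorname{Re}(e^{i\pi/4}w)$. We show that $\ell(E)>0$ whenever $\Theta(t)\ge\Theta^*$.

**Lemma 5.** *Put $\phi_l=1+1/u_l$. Every product of distinct $\phi_l$ with $l\le L$ satisfies $\ell\ge1/\sqrt2$ in each of the following cases:*

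- *$L=0$;*
- *$L=2$ and $bt\ge\frac12$;*
- *$L=4$, $t\ge2$, $bt\ge1$ and $b^2t^2\ge\frac53b+\frac34$.*

*Proof.* Write $\phi_l=1+p_l-iq_l$. Then $0<q_l\le1/(lbt)$ and $p_1,p_2\ge0$. For $w=x-iy$, we have $\sqrt2\,\ell(w)=x+y$ and
$$\sqrt2\,\ell(w\phi_l)=(1+p_l)(x+y)+q_l(x-y).$$
The case $L=2$ follows at once.

Let $L=4$. Then $p_3\ge-q_3/2$ and $p_4\ge-q_4$. So each of $1,\phi_3,\phi_4,\phi_3\phi_4$ has $x+y\ge1$. Each also has $x\ge y\geq 0$, since $\arcsin\frac13+\arcsin\frac14<\frac\pi4$. Hence multiplying by $\phi_2$ preserves $x+y\ge1$.

Next, $p_3\ge-1/(3bt^2)$ and $p_4\ge-1/(2bt^2)$. So the products obtained so far have
$$x\ge1-\frac5{6bt^2}-\frac3{8b^2t^2}\ge\frac12.$$
As $q_1\le1$, multiplying by $\phi_1$ leaves $\sqrt2\,\ell$ at least $\min(x+y,2x)\ge1$. ∎

By (P), $|h_j(w)|\le P_j(w)$ for $|\operatorname{Im}w|=t$, where
$$P_j(w)^2=\prod_{1\le l<j}\Big(1+\frac{(1+2lba_l)_+}{l^2b^2(a_l^2+t^2)}\Big),\qquad a_l=\operatorname{Re}w-l-1.$$
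In (4) for $h_m(z)$, keep the constant term and the terms with $l\le L$. By (P) and Lemma 5, their sum has $\ell\ge1/\sqrt2$. Estimate everything else in (5) by its modulus, using (7) and Lemma 3(d). We get
$$\ell(E)\ge\frac1{\sqrt2}-\sum_{1\le i\le m/2}\frac{b_ib_j}{b_m}U_i,\tag{13}$$
where $j=m-i$ and
$$U_i=\epsilon_i\frac{mK\,|z-2|\,P_i(1+i-z)P_j(z-i)}{ij\,|z||z-i||z-i-1|}+\sum_{l\in\{i,j\},\ l>L}\frac{P_l(z)}{l\,|z-l-1|}.$$
By (9) and Lemma 3(a), $b_m\ge\sum_iD_ib_ib_j$, where
$$D_1=g_mb+\tfrac m{m-1}e_{m-1}(m),\qquad D_i=\epsilon_i\tfrac m{m-1}\big(e_i(m)+e_j(m)\big)\quad(i\ge2).$$
Since $b_ib_j\le b_{m-1}$, it follows that $\ell(E)>0$ as soon as
$$R:=\Big(U_1+\sum_{i\ge2}(U_i-.7D_i)_+\Big)\Big/D_1\le.7.$$
For fixed $L$, the quantity $R$ decreases in both $t$ and $b$.

*The range $5\le m\le15$, $t\ge.2$.* Use the grid in the first row below, and at each corner take the largest $L$ allowed by Lemma 5. The tightest case is $m=5$:

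| $t$ | 6.3 | 5.7 | 5 | 4.2 | 3.2 | 2.6 | 2 | 1.5 | .9 | .5 | .2 |
|---|---|---|---|---|---|---|---|---|---|---|---|
| $b\ge$ | .166 | .195 | .24 | .314 | .441 | .725 | 1.01 | 1.52 | 2.37 | 5.9 | 27 |
| $R<$ | .66 | .63 | .59 | .58 | .60 | .40 | .36 | .48 | .43 | .22 | .09 |

For $6\le m\le15$, the same grid gives $R<.62$ at every corner.

*The remaining ranges.* Put $p=1/(bt)$ and $\Pi_j(p)=\prod_{1\le l<j}(1+p/l)$. Then $|h_j|\le\Pi_j(p)$ and $|Y_i/z|\le9/t$. Also $b_ib_j/b_m\le1/(g_mb)$. The number $p\,\Pi_j(p)/j$ is the coefficient of $x^j$ in $(1-x)^{-p}$. Squaring this series gives
$$p\,{\sum}'\frac m{ij}\Pi_i(p)\Pi_j(p)=\Pi_m(2p)-\Pi_m(p).$$
Hence
$$|E-1|\le9\big(\Pi_m(2p)-1\big)/g_m.\tag{14}$$
Note that $C(t)=mt/2$ for $t\le\sigma-2$.

If $5\le m\le15$ and $t\le.2$, Lemma 4 gives $bt\ge.2(e^{39/m}-1)$. Then the right side of (14) is less than $.35$.

If $m\ge16$, then $bt\ge8.4/m$. For $t\le\sigma-2$ this follows from Lemma 4 and $b/\log(1+b)>1.08$. For $t\geq\sigma-2$ it follows from $b\ge.166$. We have $\Pi_{16}(16/4.2)<2930$ and $g_{16}>45000$. On passing from $m$ to $m+1$, the quantity $\Pi_m(m/4.2)$ grows by a factor less than 2, while $g_m$ grows by a factor greater than 4. So the right side of (14) is less than $.6$.

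In both cases $\ell(E)>0$. By Lemma 2(a), $\mathrm{RH}_n$ holds for $d\ge2$ and all $n\ge2$.

## 4. The Field of Rationals

### (4.1) Estimates for the Period

Let $F=\mathbf Q$. It is a theorem of Ki [4] that all zeros of $Z_{\mathbf Q,4}$ and $Z_{\mathbf Q,5}$ are simple and lie on the central line; see also [5, §1]. So let $m\ge5$.

Evaluating (8) at integers determines $W_k$ from $\xi(2),\dots,\xi(k)$. For $k=2,\dots,14$, the rounded ratios $W_k/W_{k-1}$ are
$$.02360,\ .04685,\ .06419,\ .07811,\ .09043,\ .1024,\ .1151,\ .1295,\ .1472,\ .170,\ .202,\ .249,\ .319.$$
Beyond this we use (10), with $\eta_1(k)=\xi(k)-\frac1{k(k-1)}$.

Iterating (4) gives $h_j=\sum_{r\ge0}h_{j,r}$. Here $h_{j,r}$ is $p_{j,r}$ times an average of products of $r$ factors $1/(w-l-1)$, and
$$p_{j,r}=\frac1{(r+1)!\,W_j}\sum_{k_0+\dots+k_r=j,\ k_i\ge1}W_{k_0}\cdots W_{k_r}.$$
Indeed, if every such factor is replaced by $1/t$, then $\sum A_jx^j$ becomes $\exp(\sum W_kx^k/t)$. Put
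$$H_j=\sum_{r\ge0}p_{j,r}t^{-r},\qquad\varepsilon_j=\sum_{r\ge2}p_{j,r}t^{-r}.$$
Then $|h_j(w)|\le H_j$ for $|\operatorname{Im}w|=t$.

*The range $m\ge22$.* Since $\operatorname{Re}\,\Gamma'/\Gamma(w)\le\log|w|$ for $\operatorname{Re}w\geq 1$, we have
$$\Theta(t)\le\frac t2\log\frac{|z+2|}{2\pi}+\log\zeta(\sigma).$$
So $\Theta\ge\pi$ forces $t\ge160/n$. By (5), (7) and (10),
$$|E-1|\le\frac{|z-1|}t\sum_{r\ge1}\frac{2^rp_{m,r}}{t^r}\le\frac{|z-1|}t\sum_{r=1}^{m-1}v_r,$$
$$v_r=\binom{m-1}r\frac{2^r}{(r+1)!\,t^r\,\eta_1(m)\cdots\eta_1(m-r+1)}.$$
This bound decreases in $t$, so take $t=160/n$. With $j=m-r$,
$$\frac{v_{r+1}}{v_r}=\frac{(j-1)(m+1)}{80(m-j+1)(m-j+2)\,\eta_1(j)}.$$
For fixed $j$ this decreases in $m$. It is less than $\frac14$ for $m=22$, and for $m=j+1\geq23$, because $\eta_1(22)>12.3$ and $\eta_1(j+1)>1.8\,\eta_1(j)$ for $j\ge22$. The same two bounds give $v_1|z-1|/t<.45$. Hence $|E-1|<.6$, and Lemma 2(a) applies with $\beta=0$.

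*The range $5\le m\le21$.* Put $T=21-m/2$ for $m\le8$, and $T=20.5-m/2$ for $m\ge9$. We have
$$\Theta(t)\le\operatorname{Im}\log\Gamma(1+z/2)-\tfrac t2\log\pi+\log\zeta(\sigma).$$
The right side is convex in $t$, and is less than $5\pi/4$ at $t=0$ and at $t=T$. So it suffices to prove that $\ell(E)>0$ for $t\ge T$.

Put
$$\kappa=\log\frac{\zeta(\sigma-1)}{\zeta(\sigma)}+\frac1{2T},\qquad y=e^\kappa\sqrt{2\pi/T},\qquad\delta=\kappa+\frac{3\sigma-1}{2T}.$$
Integrating by parts in (12) gives $Y_1=e^{\vartheta}\sqrt{2\pi/(z-1)}$ with $|\vartheta|\le\kappa$. So $|Y_1|\le y$, and
$$\psi:=\arg(-e^{i\pi/4}Y_1/z)\in[\tfrac\pi2-\kappa,\ \tfrac\pi2+\delta].$$
By (7), $|Y_i/z|\le y|z-2|/t^2$. Finally, $\ell(h_{m,1}(z))\ge0$, because each denominator $a+it$ has $|a|\le\sigma-1\le t$.

For $13\le m\le21$, these bounds suffice. They give
$$\ell(E)\ge\frac1{\sqrt2}-\varepsilon_m-\frac{yW_{m-1}}{tW_m}H_{m-1}-\frac{y|z-2|}{t^2}{\sum_{i\ge2}}'\frac{W_iW_j}{W_m}H_iH_j.$$
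The three subtracted terms decrease in $t$. At $t=T$ their sum is less than $.65$, the largest value occurring for $m=13$.

For $5\le m\le12$, we make three refinements.

(i) For $|a|\le t$, we have $\sqrt2\,t\,\ell(1/(a+it))\ge1-1.21(-a)_+/t$. In $h_{m,1}(z)$, the weighted mean of $(-a)_+$ is less than $.55$. Hence $\ell(h_{m,1}(z))\ge2p_{m,1}/(3t)$.

(ii) In $h_{m-1}(z-1)$, the denominators have $1-\sigma\le a\le\sigma-3$. The range of $\psi$ then gives $\operatorname{Re}(e^{i\psi}/(a+it))\ge c/t$, with $c=.7$ for $m\le9$ and $c=0$ for $10\le m\le12$. So
$$\operatorname{Re}\big(e^{i\psi}h_{m-1}(z-1)\big)\ge-\sin\delta+c\,p_{m-1,1}/t-\varepsilon_{m-1}.$$

(iii) Suppose that $\operatorname{Re}w\le2$; up to conjugation, $\operatorname{Im}w=t$. For the arguments occurring in (5), $h_{j,1}$ then lies in the third quadrant and $h_{j,2}$ in the second. Their real parts add up to more than $-2$, and $p_{j,2}/t\le p_{j,1}$. Hence
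$$|h_j(w)|\le\widetilde H_j:=\sqrt{1+p_{j,1}^2/t^2}+\sum_{r\ge3}p_{j,r}t^{-r}.$$

Let $H_j^*=\widetilde H_j$ if $\sigma-i\le2$, and $H_j^*=H_j$ otherwise. Altogether, $\ell(E)\ge\mathcal L(t)$, where
$$\begin{aligned}\mathcal L(t)=\frac1{\sqrt2}+\frac{2p_{m,1}}{3t}-\varepsilon_m&-\frac{yW_{m-1}}{tW_m}\Big(\sin\delta-\frac{c\,p_{m-1,1}}t+\varepsilon_{m-1}\Big)_+\\&-\frac{y|z-2|}{t^2}{\sum_{i\ge2}}'\frac{W_iW_j}{W_m}\widetilde H_iH_j^*.\end{aligned}$$
The listed ratios give $c\,y\,p_{m-1,1}W_{m-1}/W_m\le p_{m,2}$. So $t(1/\sqrt2-\mathcal L(t))$ decreases, and it suffices to check that $\mathcal L(T)>0$:

| $m$ | 5 | 6 | 7 | 8 | 9 | 10 | 11 | 12 |
|---|---|---|---|---|---|---|---|---|
| $\mathcal L(T)>$ | .07 | .14 | .22 | .18 | .23 | .17 | .31 | .42 |

For $m=5$, the five terms are $.707+.631-.563-.209-.485$. Lemma 2(a) completes the case $F=\mathbf Q$.

### (4.2) The Riemann Hypothesis

The zeros of $Z_{F,n}(s)$ are those of $X_n(ns)$. Sections 2 to 4 therefore establish the following

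**Main Theorem.** *Let $F$ be any number field and let $n\ge2$. Then all zeros of the rank $n$ non-abelian zeta function $Z_{F,n}(s)$ are simple and lie on the line $\operatorname{Re}s=\frac12$.*

*Remarks.* (1) The main theorem of [8] gives the continuation, the poles and the functional equation. The Riemann hypothesis was known in rank two, by Lagarias–Suzuki [6] over $\mathbf Q$ and by Weng [9] over every $F$. Over $\mathbf Q$, it was also known in rank three by Suzuki [7], and in ranks four and five by Ki [4]. For general rank over $\mathbf Q$, it was known for all but finitely many zeros, by Weng and Ki–Komori–Suzuki [5, 10]. The low-lying zeros are left open in [5]. Of these results, the proof above relies only on the two cases from [4].

(2) Lemma 1 is in the spirit of Kaluza's theorem [3]. Lemma 2 is an argument of Hermite–Biehler type. Extracting lower bounds from a functional equation, as in Lemma 3(a), is a device familiar from regulator bounds [2] and linear programming bounds [1].

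(3) In rank one, $Z_{F,1}$ is the completed Dedekind zeta function. The argument says nothing about its zeros.
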